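# The non-relativistic limit of the Einstein–Klein–Gordon equations: post-Newtonian expansions to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the post-Newtonian approximation for an isolated, self-gravitating massive scalar field is asymptotic to general relativity at every order. Each Schwartz solution of the Schrödinger–Poisson system, with no smallness or symmetry assumption, is the limit as $c\to\infty$ of exact asymptotically flat solutions of the Einstein–Klein–Gordon equations. These solutions have complete expansions in powers of $1/c$ and $\log c$, valid jointly in the near zone and the wave zone, on every bounded time interval. Moreover, every matched post-Newtonian solution, of finite or infinite order, approximates such an exact family to that order. The proof combines a polyhomogeneous construction on a resolved space with a nonlinear stability estimate that is uniform in $c$.

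## 1. Introduction

We study the limit $c\to\infty$ of the Einstein–Klein–Gordon system

$$
\operatorname{Ric}(g)=\frac{8\pi}{c^4}\,\mathsf T,\qquad (\Box_g-c^2)\phi=0,\qquad 
\mathsf T_{\mu\nu}=\operatorname{Re}\big(\partial_\mu\phi\,\overline{\partial_\nu\phi}\big)+\tfrac12c^2|\phi|^2g_{\mu\nu}. \tag{1.1}
$$

Newton's constant, Planck's constant and the particle mass equal $1$. Greek indices refer to the coordinates $(ct,x)$, $x\in\mathbb R^3$. We write $g=\eta+h$, with $\eta=\operatorname{diag}(-1,1,1,1)$. The field $\phi$ may be real or complex. To leading order one expects

$$
\phi\approx e^{-ic^2t}\psi_++e^{ic^2t}\psi_-,\qquad h_{\mu\nu}\approx 2c^{-2}U\delta_{\mu\nu},
$$

where $\psi_\pm$ solve the Schrödinger–Poisson system

$$
\pm i\partial_t\psi_\pm+\tfrac12\Delta\psi_\pm+U\psi_\pm=0,\qquad U=|x|^{-1}*\rho,\qquad \rho=|\psi_+|^2+|\psi_-|^2. \tag{1.2}
$$

Schwartz data for (1.2) give a global solution in $C^\infty(\mathbb R;\mathcal S(\mathbb R^3))$; see [GV80, HO89].

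Hassell, Jia, Sussman and Vasy [HJSV25a, HJSV25b] analyzed the second equation of (1.1), uniformly in $c$, on a prescribed spacetime. They showed how a $c^{-2}$ term in the metric becomes a Newtonian potential. When the field generates the metric, the corrections to this picture form the post-Newtonian series, on which analytic gravitational-wave calculations rest. The series is obtained by formal matching of expansions. Whether it is asymptotic, at all orders, to exact solutions describing an isolated system is a long-standing question [ERGH76, FS83, Ren92, Oli09]. We answer it for (1.1).

The argument has three components:

- a resolved space carrying the near zone $|x|\sim1$ and the wave zone $|x|\sim c$ as boundary faces;
- a proof that no obstruction arises at any order, either from the field equations or from the gauge condition;
- a nonlinear stability estimate whose constants do not grow with $c$.

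Our first main result is the following.

**Theorem 1.1.** *Let $\psi_\pm$ solve (1.2) with arbitrary Schwartz data, and fix $\lambda\in(1/2,1)$. There is a family of smooth initial data on $\mathbb R^3$, defined for large $c$, which satisfy the constraint equations and are asymptotically flat of order $\lambda$, with the following properties.*

*For each $T>0$ and all $c\ge c_0(T)$, the solution of (1.1) exists in harmonic coordinates on $[0,T]\times\mathbb R^3$. In the near zone, meaning for $x$ in a compact set,*

$$
h\sim\sum_{k\ge2}\sum_{j=0}^{J_k}\frac{(\log c)^j}{c^k}\,h^{\mathrm n}_{kj}(t,x,c^2t),\qquad 
\phi\sim\sum_{k\ge0}\sum_{j=0}^{J_k}\frac{(\log c)^j}{c^k}\,\phi_{kj}(t,x,c^2t).
$$

*The coefficients are smooth, independent of $c$, and $2\pi$-periodic in the last variable. The leading terms are $2c^{-2}U\delta_{\mu\nu}$ and $e^{-ic^2t}\psi_++e^{ic^2t}\psi_-$. In the wave zone, meaning for $X=x/c$ in a compact subset of $\mathbb R^3\setminus0$,*

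$$
h(t,cX)\sim\sum_{k\ge3}\sum_{j=0}^{J_k}\frac{(\log c)^j}{c^k}\,h^{\mathrm w}_{kj}(t,X),\qquad \phi=O(c^{-\infty}).
$$

*The expansions hold jointly: there is a polyhomogeneous pair $(h^{\mathrm f},\phi^{\mathrm f})$, in the sense of §2, such that $h-h^{\mathrm f}$, $\phi-\phi^{\mathrm f}$ and all their derivatives are $O(c^{-\infty})$ uniformly on $[0,T]\times\mathbb R^3$. If $\psi_-=\overline{\psi_+}$, then $\phi$ is real.*

The second result says that a post-Newtonian calculation, carried out to any order, describes an exact solution. For $R>0$ put

$$
\mathcal D_R=\{t\ge0,\ t+|X|<R\}.
$$

An *approximate solution of order $m$* is a polyhomogeneous pair with the Newtonian leading terms above and with small errors. Up to logarithms, the errors are $O(c^{-m}\langle x\rangle^{-2})$ in the reduced Einstein equations, $O(c^{2-m})$ in the Klein–Gordon equation, and $O(c^{-m}\langle x\rangle^{-1})$ in the harmonic gauge condition. The precise definition is in §3.2.

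**Theorem 1.2.** *Let $3\le m\le\infty$, and let $(h',\phi')$ be an approximate solution of order $m$ on $\mathcal D_R$. Then the family in Theorem 1.1 can be chosen so that, for some $J$,*

$$
h-h'=O\big(c^{-m}(\log c)^J\big),\qquad \phi-\phi'=O\big(c^{2-m}(\log c)^J\big),
$$

*uniformly for $(t,x/c)$ in compact subsets of $\mathcal D_R$. For $m=\infty$, both differences are $O(c^{-\infty})$.*

No hypothesis is made outside $\mathcal D_R$. A formal scheme may therefore use any prescription for excluding incoming radiation, and the exact solutions inherit it on $\mathcal D_R$.

The wave-zone series contains the radiation. Write $\mathrm{TF}$ for the trace-free part of the spatial components of a tensor, and set $Q_{ij}(t)=\int\rho\,(x_ix_j)^{\mathrm{TF}}\,dx$.

**Corollary 1.3.** *Given $R$, the family in Theorem 1.1 can be chosen so that, on compact subsets of $\{X\ne0,\ t-|X|>-R\}$ and with $r=|x|=c|X|$,*

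$$
h^{\mathrm{TF}}_{ij}=\frac{2}{c^4r}\,\ddot Q_{ij}\Big(t-\frac rc\Big)+O\big(c^{-6}(\log c)^J\big).
$$

Thus Einstein's quadrupole formula is the first term of a complete asymptotic series. For the other families we construct, the formula holds after adding source-free waves (Proposition 4.4).

**Remark 1.4.** We do not prove that the series converge, that they hold on time intervals growing with $c$, or that they extend to null infinity. The initial data are prepared; Proposition 5.2 shows that perturbing them by a high power of $1/c$ preserves a correspondingly long part of the expansion. We allow logarithms because formal calculations produce them [BD88, Bla14], but we do not compute their coefficients.

**Remark 1.5.** The closest earlier work known to us is the following.

- Matched expansions were introduced in this subject by Burke [Bur71]. They were developed formally to all orders by Blanchet and Damour [BD86] and Poujade and Blanchet [PB02]. The two-zone ansatz comes from these works, as does the idea of solving wave equations first and repairing the gauge afterwards.
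- Rendall [Ren92] found that an ansatz in pure powers with decaying coefficients cannot in general be continued beyond low orders. Damour and Schmidt [DS90] studied when perturbation series in general relativity are asymptotic to exact solutions.
- For isolated systems, the Newtonian limit was proved by Rendall for Vlasov matter [Ren94] and by Oliynyk for fluids [Oli07]. Oliynyk justified the first post-Newtonian correction [Oli09]. He reached all orders on the torus [Oli10], where there is no wave zone.
- Radiation formulas were proved for electromagnetic and scalar models in [BKRR06]. The preprint [EV23] treats the quadrupole formula for Einstein–Vlasov solutions near Minkowski space.
- For (1.1), the limit (1.2) was derived formally in [GG12]. The Maxwell–Klein–Gordon analogue of the leading order is proved in [BMS04, MN03].
- Constructing a polyhomogeneous formal solution on a blown-up space and then correcting it is a standard strategy in Melrose's approach [Mel96]. Hintz applied it to the Einstein equations in a different singular limit [Hin23].

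We know of no earlier theorem that justifies the expansion to all orders for an isolated self-gravitating system.

### 1.1. The near zone vs. the wave zone

In [HJSV25a], the laboratory scale is paired with the much shorter Compton scale. A dynamical metric introduces a longer scale as well, since a source that changes in unit time emits waves of length $c$. The wave operator is modeled by $\Delta_x$ in the near zone and by $-\partial_t^2+\Delta_X$ in the wave zone. Neither model suffices alone. Near-zone coefficients grow at infinity, and wave-zone coefficients are singular at $X=0$. On the resolved space, each of these defects is an error at the other face, and the two can be removed alternately.

The analytic difficulty is that a metric error enters the Klein–Gordon equation multiplied by $c^2$. Energy estimates alone then allow growth like $e^{C\sqrt c\,t}$, which would overwhelm an $O(c^{-\infty})$ remainder. However, the matter is localized, and waves cross it in time $1/c$. Local energy decay converts this into the missing factor of $c$.

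### 1.2. Outline

- §2 defines the function classes and solves the model problems.
- §3 describes the equations and their linearization in these classes.
- §4 constructs formal solutions and computes the first radiative coefficient.
- §5 proves the uniform estimates and the main theorems.

Appendix A lists the notation.

## 2. The resolved space and its model problems

Put

$$
\epsilon=1/c,\qquad s=ct,\qquad X=\epsilon x,\qquad \theta=c^2t .
$$

We write $\nabla=\nabla_x$, $\partial=(\partial_s,\nabla)$, $\Box=-\partial_s^2+\Delta_x$ and $\Box_X=-\partial_t^2+\Delta_X$. Time ranges over $[0,\infty)$, and all bounds are uniform on bounded $t$-intervals. Fix a cutoff $\chi\in C_c^\infty(\{|y|<2\})$ equal to $1$ on $\{|y|\le1\}$.

Let $\mathrm{Sym}^{-\sigma}$ be the space of smooth functions satisfying $|\partial_{t,X}^\alpha w|\le C_\alpha\langle X\rangle^{-\sigma-|\alpha|}$ for all $\alpha$. A *free wave* is a solution of $\Box_Xw=0$ that is smooth everywhere, including at $X=0$.

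### 2.1. Polyhomogeneous functions

Blow up $\{\epsilon=0,X=0\}$ in $[0,1)_\epsilon\times\mathbb R^3_X$. The resulting space has two faces over $\epsilon=0$: the near face, with defining function $\epsilon\langle x\rangle$, and the wave face, with defining function $\langle x\rangle^{-1}$.

For integers $a,b$, let $\mathcal A^{a,b}$ consist of the functions of $(t,x,\epsilon)$ with the following two properties.

- On $|X|\le2$ they are polyhomogeneous [Mel96], smoothly in $t$. The exponents are integers, at least $a$ at the near face and at least $b$ at the wave face. Finitely many powers of the logarithm occur at each exponent.
- On $|X|\ge1$ they have an expansion in $\epsilon^k(\log\epsilon)^j$, $k\ge b$, in the Fréchet space $\mathrm{Sym}^{-\lambda}$. The expansion is stable under $\epsilon\partial_\epsilon$.

We use the following standard properties.

**(P1)** Each $u\in\mathcal A^{a,b}$ has the two expansions

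$$
u\sim\sum_{k\ge a,\,j}\epsilon^k(\log\epsilon)^ju^{\mathrm n}_{kj}(t,x),\qquad 
u\sim\sum_{k\ge b,\,j}\epsilon^k(\log\epsilon)^ju^{\mathrm w}_{kj}(t,X).
$$

We call these coefficients the near and wave coefficients of order $k$. The near coefficient is polyhomogeneous at infinity, with exponents at least $b-k$ in $|x|^{-1}$. The wave coefficient is polyhomogeneous at $X=0$, with exponents at least $a-k$ in $|X|$. The two expansions agree at the corner, on substituting $X=\epsilon x$. If the near coefficients of order $a$ vanish, then $u\in\mathcal A^{a+1,b}$. If the wave coefficients of order $b$ vanish, then $u\in\mathcal A^{a,b+1}$.

**(P2)** Conversely, if $p$ and $w$ have the properties of the leading coefficients in (P1), then

$$
\epsilon^a(\log\epsilon)^j\chi(X)\,p(t,x),\qquad \epsilon^b(\log\epsilon)^j\big(1-\chi(x)\big)\,w(t,X)
$$

lie in $\mathcal A^{a,b}$. The cutoff $1-\chi(x)$ may be omitted if $w$ is smooth and $a\le b$.

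**(P3)** We have $\mathcal A^{a,b}\mathcal A^{a',b'}\subset\mathcal A^{a+a',b+b'}$ and $\partial\mathcal A^{a,b}\subset\langle x\rangle^{-1}\mathcal A^{a,b}$. The operator $\Box$ acts on leading near coefficients as $\Delta_x$, and on wave coefficients as $\epsilon^2\Box_X$.

**(P4)** A series whose terms have both orders tending to infinity can be summed asymptotically.

### 2.2. Compton oscillations

Until §5, we treat $\theta\in\mathbb R/2\pi\mathbb Z$ as an independent variable, so that $\partial_s=\epsilon\partial_t+c\,\partial_\theta$. We write $[f]$ for the mean of $f$ in $\theta$.

Let $\mathcal S^a$ consist of the functions with an expansion $\sum_{k\ge a,j}\epsilon^k(\log\epsilon)^jf_{kj}(t,x,\theta)$ in the space of functions that are smooth in $(t,\theta)$ and Schwartz in $x$. Then $\mathcal A^{a,b}\mathcal S^{a'}\subset\mathcal S^{a+a'}$, and $[\mathcal S^a]\subset\langle x\rangle^{-d}\mathcal A^{a,b}$ for all $b,d$.

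The classes for metrics, for their errors, and for matter fields are

$$
\mathcal H^{a,b}=\mathcal A^{a,b}+\mathcal S^{a+2},\qquad 
\mathcal F^{a,b}=\langle x\rangle^{-2}\mathcal A^{a,b}+\mathcal S^{a},
$$

$$
\mathcal M^{a}=\{e^{-i\theta}f_++e^{i\theta}f_-+f':\ f_\pm\in\mathcal S^a,\ \partial_\theta f_\pm=0,\ f'\in\mathcal S^{a+2}\}.
$$

On functions of $(t,x,\theta)$,

$$
\Box=-c^2\partial_\theta^2-2\partial_t\partial_\theta+\Delta_x-\epsilon^2\partial_t^2. \tag{2.1}
$$

Consequently,

$$
\begin{gathered}
\partial\mathcal H^{a,b}\subset\langle x\rangle^{-1}\mathcal A^{a,b}+\mathcal S^{a+1},\qquad 
\partial\nabla\mathcal H^{a,b}\subset\langle x\rangle^{-2}\mathcal A^{a,b}+\mathcal S^{a+1},\\
\partial^2\mathcal H^{a,b}\subset\mathcal F^{a,b},\qquad (\Box-c^2)\mathcal M^a\subset\mathcal S^a .
\end{gathered} \tag{2.2}
$$

By Taylor's formula, $F(h)-F(0)\in\mathcal H^{2,3}$ whenever $F$ is smooth near $0$ and $h\in\mathcal H^{2,3}$.

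A function is *residual* if it belongs to the relevant class for all orders. It belongs to a class *on $\mathcal D_R$* if it does so after multiplication by any $\zeta(t,X)\in C_c^\infty(\mathcal D_R)$.

### 2.3. The model problems

Say that a function has *degree $\ell\in\mathbb Z$* if it is a finite sum $r^\ell\sum_j(\log r)^ja_j(t,\omega)$ with smooth $a_j$, in polar coordinates.

**Lemma 2.1.** *The Laplacian maps the functions of degree $\ell$ onto those of degree $\ell-2$. It has a right inverse that acts separately at each $t$.*

*Proof.* With $y=\log r$,

$$
\Delta(r^\ell b)=r^{\ell-2}\big(\partial_y^2+(2\ell+1)\partial_y+\ell(\ell+1)+\Delta_\omega\big)b .
$$

On the orthogonal complement of the kernel of $\ell(\ell+1)+\Delta_\omega$, invert by a Neumann series. The series terminates because $b$ is a polynomial in $y$. On the kernel, $\partial_y(\partial_y+2\ell+1)$ is surjective on polynomials. ∎

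**Lemma 2.2 (near zone).**

*(a) If $f(t,x)$ is smooth and polyhomogeneous at infinity with exponents at least $3$, then $\Delta^{-1}f=-(4\pi|x|)^{-1}*f$ is polyhomogeneous with exponents at least $1$.*

*(b) If $F_\pm\in C^\infty([0,\infty);\mathcal S(\mathbb R^3))$, then the system*

$$
(\pm2i\partial_t+\Delta+2U)f_\pm+4\psi_\pm\Big(|x|^{-1}*\operatorname{Re}\big(\overline{\psi_+}f_++\overline{\psi_-}f_-\big)\Big)=F_\pm,\qquad f_\pm|_{t=0}=0,
$$

*has a unique solution in the same space.*

*Proof.* For (a), remove the expansion of $f$ by Lemma 2.1 and asymptotic summation. The remainder is Schwartz, so its Newton potential has a multipole expansion. The resulting solution decays, and therefore equals $\Delta^{-1}f$.

For (b), consider the spaces with norms $\sum_{|\alpha|+|\beta|\le N}\|x^\alpha\nabla^\beta f\|_{L^2}$. The free Schrödinger group and the two potential terms are bounded on each of them, locally uniformly in $t$. Duhamel iteration gives the solution, and the equation gives its time derivatives. ∎

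**Lemma 2.3 (wave zone).**

*(a) Let $G(t,X)$ be polyhomogeneous at $X=0$ with exponents at least $-2$, and of class $\mathrm{Sym}^{-\lambda-2}$ away from $X=0$. Then $\Box_Xw=G$ has a solution on $X\ne0$ with exponents at least $0$, of class $\mathrm{Sym}^{-\lambda}$ away from $X=0$. If $G$ vanishes on $\mathcal D_R$, so does $w$.*

*(b) If $w$ is polyhomogeneous at $X=0$ with exponents at least $0$, and $\Box_Xw=0$ on $X\neq0$, then $w$ is a free wave.*

*Proof.* First note that the Cauchy problem with data in $\mathrm{Sym}^{-\lambda}\times\mathrm{Sym}^{-\lambda-1}$ and source in $\mathrm{Sym}^{-\lambda-2}$ has its solution in $\mathrm{Sym}^{-\lambda}$. Kirchhoff's formula gives the undifferentiated bound for bounded $t$. Each first derivative solves a problem of the same type with $\lambda$ increased by $1$, so the other bounds follow by induction.

For (a), let $G_\ell$ be the term of degree $\ell$ in the expansion of $G$. By Lemma 2.1, solve

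$$
\Delta_Xw_\ell=G_{\ell-2}+\partial_t^2w_{\ell-2},\qquad \ell=0,1,\dots,\qquad w_{-1}=w_{-2}=0 .
$$

Sum the $w_\ell$ asymptotically, using cutoffs in $X$, to obtain $w'$ supported in $|X|\le1$. Then $G-\Box_Xw'$ vanishes to infinite order at $X=0$, so it is smooth. Add to $w'$ the solution of the Cauchy problem with this source and zero data. If $G=0$ on $\mathcal D_R$, then $w'=0$ for $t<R$, and finite propagation speed gives the last assertion.

For (b), the terms of $w$ satisfy $\Delta_Xw_\ell=\partial_t^2w_{\ell-2}$. Suppose inductively that $w_{\ell-2}$ is a homogeneous polynomial in $X$. After subtracting a homogeneous polynomial from $w_\ell$, we obtain a harmonic function on $\mathbb R^3\setminus0$ of degree $\ell\ge0$. Its singularity is removable, so it is a polynomial. The expansion of $w$ is therefore a Taylor series, and $w$ is smooth. ∎

The last model problem concerns the gauge. For a symmetric tensor $k(t,X)$, let $\kappa=k-\frac12\eta\operatorname{tr}_\eta k$. Define $(\mathcal G_Xk)^\mu=\partial_\nu\kappa^{\mu\nu}$, with derivatives taken in $(t,X)$.

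**Lemma 2.4.** *Let $C^\mu\in\mathrm{Sym}^{-\lambda-1}$ be a free wave. There is a symmetric free wave $k\in\mathrm{Sym}^{-\lambda}$ with $\mathcal G_Xk=C$. We may require either one of the following:*

*(i) $k^{\mathrm{TF}}=0$;*

*(ii) $k=0$ on $\mathcal D_R$, provided that $C=0$ on $\mathcal D_R$.*

*Proof.* Both sides of $\mathcal G_Xk=C$ are free waves, so it suffices to match their Cauchy data. At $t=0$, define $\partial_t\kappa^{0\mu}=C^\mu-\partial_j\kappa^{\mu j}$. The remaining conditions are

$$
\Delta\kappa^{00}-\partial_i\partial_j\kappa^{ij}=\partial_tC^0-\partial_iC^i,\qquad 
\Delta\kappa^{0i}+\partial_j\partial_t\kappa^{ij}=\partial_tC^i. \tag{2.3}
$$

The right sides lie in $\mathrm{Sym}^{-\lambda-2}$.

For (i), take $\kappa^{ij}=\partial_t\kappa^{ij}=0$. Since $0<\lambda<1$, the operator $\Delta^{-1}$ maps $\mathrm{Sym}^{-\lambda-2}$ to $\mathrm{Sym}^{-\lambda}$, and this solves (2.3).

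For (ii), take $\kappa^{0\mu}=0$ at $t=0$. We use explicit support-preserving inverses of the divergence; compare [MOT23]. Put

$$
(Pf)^j=X^j\int_0^1\tau^2f(\tau X)\,d\tau .
$$

Then $\partial_j(Pf)^j=f$. The operator $P$ maps $\mathrm{Sym}^{-\sigma}$ to $\mathrm{Sym}^{1-\sigma}$ for $\sigma<3$, and it preserves vanishing on balls centered at $0$. Given a vector field $f^i$, set

$$
p^{ij}=(Pf^i)^j,\qquad A^{ij}=\tfrac12(p^{ij}-p^{ji}),\qquad B^{lij}=(PA^{ij})^l,
$$

$$
\pi^{ij}=\tfrac12(p^{ij}+p^{ji})+\partial_l(B^{jil}+B^{ijl}).
$$

The tensor $\pi$ is symmetric. Since $B$ is antisymmetric in its last two indices,

$$
\partial_j\pi^{ij}=f^i-\partial_jA^{ij}+\partial_lA^{il}=f^i .
$$

This gives $\partial_t\kappa^{ij}\in\mathrm{Sym}^{-\lambda-1}$ solving the second equation in (2.3). Applying $P$ and then the same construction gives $\kappa^{ij}\in\mathrm{Sym}^{-\lambda}$ solving the first. All the data vanish on $|X|<R$, so $k$ vanishes on $\mathcal D_R$. ∎

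## 3. The equations

### 3.1. Harmonic reduction

Let $\Gamma_{\mu\alpha\beta}=g_{\mu\nu}\Gamma^\nu_{\alpha\beta}$, and define

$$
\mathcal G_\mu=g^{\alpha\beta}\Gamma_{\mu\alpha\beta},\qquad 
\mathcal B_{\mu\nu}=2g^{\alpha\beta}g^{\gamma\delta}\big(\partial_\alpha h_{\gamma\mu}\,\partial_\beta h_{\delta\nu}-\Gamma_{\mu\alpha\gamma}\Gamma_{\nu\beta\delta}\big).
$$

The harmonic gauge condition is $\mathcal G=0$. We normalize the wave operator by setting

$$
\Lambda=-1/g^{00}=1-h_{00}+O(h^2),\qquad H^{\alpha\beta}=\Lambda g^{\alpha\beta}-\eta^{\alpha\beta}.
$$

Since $H^{00}=0$, we may write $H^{\alpha\beta}\partial_\alpha\partial_\beta$ as $H\partial\nabla$. The reduced equations are $\mathcal E=0$ and $\mathcal K=0$, where

$$
\mathcal E=(\Box+H\partial\nabla)h-\Lambda\mathcal B+16\pi\epsilon^4\Lambda\mathsf T,\qquad 
\mathcal K=(\Box+H\partial\nabla-c^2\Lambda)\phi . \tag{3.1}
$$

Let $D$ be the covariant derivative of $g$. The usual expression for the Ricci tensor [LSKOR06] gives

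$$
\operatorname{Ric}_{\mu\nu}-8\pi\epsilon^4\mathsf T_{\mu\nu}=D_{(\mu}\mathcal G_{\nu)}-\frac{\mathcal E_{\mu\nu}}{2\Lambda},\qquad 
(\Box_g-c^2)\phi=\frac{\mathcal K}{\Lambda}-\mathcal G^\alpha\partial_\alpha\phi. \tag{3.2}
$$

Reverse the trace in the first identity and take the divergence. The Bianchi identity yields

$$
D^\alpha D_\alpha\mathcal G_\nu+\operatorname{Ric}_\nu{}^\alpha\mathcal G_\alpha
=16\pi\epsilon^4\operatorname{Re}\big(\mathcal G^\alpha\partial_\alpha\phi\,\overline{\partial_\nu\phi}\big), \tag{3.3}
$$

up to terms linear in $\mathcal E$, $\partial\mathcal E$ and $\mathcal K$. These identities remain valid with $\theta$ independent, because the operators $\partial_\mu$ are still commuting derivations.

### 3.2. Approximate solutions

Fix a solution of (1.2), and put

$$
\phi_0=e^{-i\theta}\psi_++e^{i\theta}\psi_-,\qquad \varsigma=2\operatorname{Re}\big(e^{-2i\theta}\psi_+\overline{\psi_-}\big),
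$$

$$
h_0=2\epsilon^2\chi(X)U\delta_{\mu\nu}+\epsilon^4q_{\mu\nu},\qquad q_{00}=6\pi\varsigma,\quad q_{0j}=0,\quad q_{ij}=-2\pi\varsigma\,\delta_{ij}.
$$

A *Newtonian pair* is an element $(h,\phi)$ of $(h_0+\mathcal H^{3,3})\times(\phi_0+\mathcal M^1)$. In particular $h\in\mathcal H^{2,3}$.

A Newtonian pair has *reduced order $(a,b)$* if $\mathcal E\in\mathcal F^{a,b}$ and $\mathcal K\in\mathcal S^{a-2}$. It is an *approximate solution of order $m$* if it has reduced order $(m,m)$ and

$$
\mathcal G\in\langle x\rangle^{-1}\mathcal A^{m,m}+\mathcal S^m .
$$

For order $m$ on $\mathcal D_R$, these memberships are required only on $\mathcal D_R$. A *formal solution* is a Newtonian pair for which $\mathcal E$, $\mathcal K$ and $\mathcal G$ are residual.

A pair given only near $\overline{\mathcal D_R}$ becomes a Newtonian pair after it is patched to $(h_0,\phi_0)$ by a cutoff in $(t,X)$. By Borel's lemma, near-zone and wave-zone series that match at the corner define such a pair.

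### 3.3. Linearization

**Lemma 3.1.** *Let $(h,\phi)$ be a Newtonian pair, let $a\ge3$ and $b\in\{a,a+1\}$, and let $(\dot h,\dot\phi)\in\mathcal H^{a,b}\times\mathcal M^{a-2}$. Adding $(\dot h,\dot\phi)$ changes $\mathcal E$, $\mathcal K$ and $\mathcal G$ by*

$$
\begin{aligned}
\delta\mathcal E&\in\Box\dot h+16\pi\epsilon^2\Sigma(\dot\phi)+\mathcal F^{a+1,b+3},\\
\delta\mathcal K&\in(\Box-c^2+2U)\dot\phi+c^2\dot h_{00}\phi_0+\mathcal S^{a-1},\\
\delta\mathcal G_\mu&\in\partial^\nu\dot h_{\mu\nu}-\tfrac12\partial_\mu\operatorname{tr}_\eta\dot h+\langle x\rangle^{-1}\mathcal A^{a+2,b+3}+\mathcal S^{a+3},
\end{aligned}
$$

*where*

$$
\Sigma(\dot\phi)_{\mu\nu}=2\delta^0_\mu\delta^0_\nu\operatorname{Re}\big(\overline{\partial_\theta\phi_0}\,\partial_\theta\dot\phi\big)+\eta_{\mu\nu}\operatorname{Re}\big(\overline{\phi_0}\,\dot\phi\big).
$$

*Moreover, every Newtonian pair is an approximate solution of order $3$.*

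*Proof.* Each term in the variation of $H\partial\nabla h-\Lambda\mathcal B$ contains two derivatives, one factor $\dot h$, and a further factor from $\mathcal H^{2,3}$. By (2.2), it lies in $\mathcal F^{a+2,b+3}$. The same count, with one derivative, gives the formula for $\delta\mathcal G$.

In $\epsilon^4\Lambda\mathsf T$, varying the metric gives an element of $\mathcal S^{a+2}$. Varying $\phi$ gives $\epsilon^2\Sigma(\dot\phi)$ modulo $\mathcal S^{a+1}$. This includes the terms quadratic in $\dot\phi$, whose order is $2a-2\ge a+1$.

In $\mathcal K$, the term $H\partial\nabla\phi$ contains at most one $\partial_s$, so its variation lies in $\mathcal S^{a-1}$. Since $\Lambda=1-h_{00}+O(h^2)$, the variation of $-c^2(\Lambda-1)\phi$ is $2U\dot\phi+c^2\dot h_{00}\phi_0$ modulo $\mathcal S^{a-1}$.

By these formulas and (2.2), it suffices to check the last assertion for $(h_0,\phi_0)$. We have $|\phi_0|^2=\rho+\varsigma$ and $|\partial_\theta\phi_0|^2=\rho-\varsigma$. Hence, modulo $\mathcal S^1$,

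$$
\epsilon^2\mathsf T_{00}=\tfrac12\rho-\tfrac32\varsigma,\qquad \epsilon^2\mathsf T_{0j}=0,\qquad \epsilon^2\mathsf T_{ij}=\tfrac12(\rho+\varsigma)\delta_{ij}.
$$

The order-$2$ near coefficient of $\mathcal E$ vanishes because $\Delta U=-4\pi\rho$ and $-\partial_\theta^2q=4q$. The order-$0$ coefficient of $\mathcal K$ vanishes by (1.2) and (2.1). The order-$2$ near coefficient of $\mathcal G$ vanishes because the trace reverse of $2U\delta_{\mu\nu}$ has only a $00$ component. ∎

## 4. Formal solutions

### 4.1. The reduced equations

**Proposition 4.1.** *Suppose that a Newtonian pair has reduced order $(a,b)$, where $a\ge3$ and $b\in\{a,a+1\}$. There is a correction in $\mathcal H^{a,b}\times\mathcal M^{a-2}$ after which $\mathcal E$ and $\mathcal K$ are residual.*

*If the pair has reduced order $(m,m)$ on $\mathcal D_R$, with $m\le\infty$, then the correction lies in $\mathcal H^{m,m}\times\mathcal M^{m-2}$ on $\mathcal D_R$.*

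*Proof.* We raise the reduced order by alternating two steps. The model operators contain no logarithms, so each power of $\log\epsilon$ is treated separately. We suppress these powers from the notation.

*From $(n,n)$ to $(n,n+1)$.* Let $\epsilon^{n+2}G(t,X)$ be the leading wave term of $[\mathcal E]$. By (P1), $G$ satisfies the hypotheses of Lemma 2.3(a). Solve $\Box_Xw=-G$, and put

$$
\dot h=\epsilon^n\big(1-\chi(x)\big)w\in\mathcal A^{n,n},\qquad \dot\phi=0 .
$$

By Lemma 3.1, the new $\mathcal E$ lies in $\mathcal F^{n,n}$ and has no leading wave term. Thus it lies in $\mathcal F^{n,n+1}$. The new $\mathcal K$ still lies in $\mathcal S^{n-2}$.

*From $(n,n+1)$ to $(n+1,n+1)$.* Let $\epsilon^nE$ and $\epsilon^{n-2}F$ be the leading near terms of $\mathcal E$ and $\mathcal K$. The mean $[E]$ has exponents at least $3$ at infinity, while $E-[E]$ and $F$ are Schwartz. We seek

$$
\dot h=\epsilon^n\chi(X)\,p(t,x)+\epsilon^{n+2}p'(t,x,\theta),\qquad 
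\dot\phi=\epsilon^{n-2}f+\epsilon^nf',\qquad f=e^{-i\theta}f_++e^{i\theta}f_- .
$$

By Lemma 3.1 and (2.1), the leading terms cancel if

$$
\Delta p-\partial_\theta^2p'+16\pi\Sigma(f)=-E, \tag{4.1}
$$

$$
\sum_\pm e^{\mp i\theta}\Big((\pm2i\partial_t+\Delta+2U)f_\pm+p_{00}\psi_\pm\Big)-(\partial_\theta^2+1)f'=-F. \tag{4.2}
$$

A direct calculation gives

$$
[\Sigma(f)]_{\mu\nu}=\delta_{\mu\nu}\operatorname{Re}\big(\overline{\psi_+}f_++\overline{\psi_-}f_-\big).
$$

We solve the mean of (4.1) by setting $p=-\Delta^{-1}([E]+16\pi[\Sigma(f)])$. Substitute this into the $e^{\mp i\theta}$ modes of (4.2). The result is the system of Lemma 2.2(b), with Schwartz forcing, and it determines $f_\pm$. By Lemma 2.2(a), $p$ has exponents at least $1$.

On the remaining Fourier modes, $\partial_\theta^2$ in (4.1) and $\partial_\theta^2+1$ in (4.2) are invertible. This determines Schwartz functions $p'$ and $f'$. Thus $(\dot h,\dot\phi)\in\mathcal H^{n,n+1}\times\mathcal M^{n-2}$, and the new pair has reduced order $(n+1,n+1)$.

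Sum the corrections asymptotically. The sum differs from its partial sums by terms of arbitrarily high order. By Lemma 3.1, $\mathcal E$ and $\mathcal K$ are therefore residual.

For the last assertion, consider a step with $n<m$. In the first step, $G$ vanishes on $\mathcal D_R$, and hence so does $w$. In the second step, $E$ and $F$ vanish for $t<R$, and hence so does the correction. The pair is therefore unchanged on $\mathcal D_R$ until $n$ reaches $m$. ∎

### 4.2. The gauge condition

The next lemma shows that the only possible gauge violation is a free wave.

**Lemma 4.2.** *Let $(h,\phi)$ be a Newtonian pair with $\mathcal E$ and $\mathcal K$ residual. Suppose that $[\mathcal G]\in\langle x\rangle^{-1}\mathcal A^{2,n}$, with $n\ge3$. Then*

$$
\mathcal G\in\langle x\rangle^{-1}\mathcal A^{n+1,n}+\mathcal S^{n+2},
$$

*and the wave coefficients of $\mathcal G$ of order $n+1$ are free waves in $\mathrm{Sym}^{-\lambda-1}$.*

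*Proof.* Multiply (3.3) by $\Lambda$. Modulo residual terms, we obtain

$$
\Box\mathcal G=-H\partial\nabla\mathcal G+B_1\partial\mathcal G+B_0\mathcal G,\qquad 
B_1\in\langle x\rangle^{-1}\mathcal A^{2,3}+\mathcal S^3,\quad B_0\in\mathcal F^{2,3}.
$$

Suppose that $\mathcal G\in\langle x\rangle^{-1}\mathcal A^{a,n}+\mathcal S^{a+1}$. This holds for $a=2$, by (2.2) and the hypothesis. Then

$$
\Box\mathcal G\in\langle x\rangle^{-3}\mathcal A^{a+2,n+3}+\mathcal S^{a+2}. \tag{4.3}
$$

Since $\partial_\theta^2$ is injective on functions of mean zero, (2.1) and (4.3) give $\mathcal G-[\mathcal G]\in\mathcal S^{a+4}$.

The near coefficients of $[\mathcal G]$ of order $a$ are harmonic by (4.3). Up to logarithms, they are $O(\langle x\rangle^{a-n-1})$. If $a\le n$, they decay and therefore vanish. We can thus increase $a$ until it equals $n+1$.

By (P1), the wave coefficients of order $n+1$ now have exponents at least $0$ at $X=0$. By (4.3), they solve $\Box_XC=0$ on $X\ne0$. Lemma 2.3(b) completes the proof. ∎

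**Proposition 4.3.** *Let $(h',\phi')$ be an approximate solution of order $m$ on $\mathcal D_R$, where $3\le m\le\infty$. There is a formal solution $(h^{\mathrm f},\phi^{\mathrm f})$ such that*

$$
(h^{\mathrm f}-h',\ \phi^{\mathrm f}-\phi')\in\mathcal H^{m,m}\times\mathcal M^{m-2}\quad\text{on }\mathcal D_R .
$$

*Proof.* The pair has reduced order $(3,3)$ globally, by Lemma 3.1. Apply Proposition 4.1. The new pair has $\mathcal E$ and $\mathcal K$ residual. By Lemma 3.1, it satisfies $[\mathcal G]\in\langle x\rangle^{-1}\mathcal A^{2,3}$ globally, and it still has order $m$ on $\mathcal D_R$.

Suppose inductively that $\mathcal E$ and $\mathcal K$ are residual and that $[\mathcal G]\in\langle x\rangle^{-1}\mathcal A^{2,n}$. By Lemma 4.2, the leading wave term of $\mathcal G$ is $\epsilon^{n+1}\sum_j(\log\epsilon)^jC_j$, where the $C_j$ are free waves. Use Lemma 2.4 to find free waves $k_j$ with $\mathcal G_Xk_j=-C_j$, and add

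$$
\dot h=\epsilon^n\sum_j(\log\epsilon)^jk_j(t,X)\in\mathcal A^{n,n}.
$$

This removes the leading wave term of $\mathcal G$. Since $\Box\dot h=0$, Lemma 3.1 shows that the new pair has reduced order $(n,n+1)$.

Apply Proposition 4.1 again. Its correction lies in $\mathcal H^{n,n+1}\times\mathcal M^{n-2}$, so it changes $[\mathcal G]$ only by an element of $\langle x\rangle^{-1}\mathcal A^{n,n+1}$. We have restored the induction hypothesis with $n+1$ in place of $n$. The total change lies in $\mathcal H^{n,n}\times\mathcal M^{n-2}$, and the order-$n$ wave coefficients of $h$ have changed exactly by the $k_j$.

Sum these changes asymptotically. The limit has $\mathcal E$ and $\mathcal K$ residual, and it satisfies the hypothesis of Lemma 4.2 for every $n$. Hence $\mathcal G$ is residual too.

When $n<m$, the $C_j$ vanish on $\mathcal D_R$, and we use option (ii) of Lemma 2.4. Then $\dot h$ vanishes on $\mathcal D_R$, so $\mathcal E$ and $\mathcal K$ remain residual there. The subsequent correction is also residual on $\mathcal D_R$. Only the steps with $n\ge m$ affect the expansion on $\mathcal D_R$, which proves the claim. ∎

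Every step in §§4.1–4.2 preserves reality of $\phi$.

### 4.3. The first radiative coefficient

Let $\zeta\in C^\infty(\mathbb R)$ equal $1$ on $[-R,\infty)$ and $0$ on $(-\infty,-R-1]$. Set

$$
w_Q(t,X)=\frac{2}{|X|}\,(\zeta\ddot Q)(t-|X|).
$$

**Proposition 4.4.** *For any formal solution, the wave coefficients of $h^{\mathrm{TF}}$ of order at most $5$ are free waves, except that the coefficient of $\epsilon^5$ is $w_Q$ plus a free wave. There is a formal solution for which all these free waves vanish.*

*Proof.* For the static metric $h_{\mu\nu}=f\delta_{\mu\nu}$, the part of $\mathcal B_{ij}$ quadratic in $f$ is $|\nabla f|^2\delta_{ij}-\partial_if\,\partial_jf$. Also $h_0^{\mathrm{TF}}=0$, so $h^{\mathrm{TF}}\in\mathcal H^{3,3}$. The mean of the trace-free part of (3.1) therefore gives

$$
\Box[h]^{\mathrm{TF}}\in\langle x\rangle^{-2}\mathcal A^{4,6}. \tag{4.4}
$$

The leading near term of (4.4) is $-16\pi\epsilon^4\Pi^{\mathrm{TF}}$, where

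$$
\Pi_{ij}=\sum_\pm\operatorname{Re}\big(\partial_i\psi_\pm\overline{\partial_j\psi_\pm}\big)+\frac1{4\pi}\partial_iU\,\partial_jU=O(\langle x\rangle^{-4}).
$$

The mass and momentum conservation laws for (1.2) give

$$
\partial_t^2\rho=\partial_i\partial_j\Big(\Pi_{ij}-\delta_{ij}\big(\tfrac14\Delta\rho+\tfrac1{8\pi}|\nabla U|^2\big)\Big).
$$

Integrating against $(x_kx_l)^{\mathrm{TF}}$, we find $\ddot Q=2\int\Pi^{\mathrm{TF}}dx$.

By (4.4), the wave coefficients of order at most $5$ solve $\Box_Xw=0$ on $X\neq0$. Those of order $3$ are free waves by Lemma 2.3(b). Subtracting them from $[h]^{\mathrm{TF}}$ leaves an element of $\mathcal A^{3,4}$. Its order-$3$ near coefficients are harmonic and decaying, so it lies in $\mathcal A^{4,4}$. Its order-$4$ wave coefficients are then free waves as well.

Subtracting these leaves an element of $\mathcal A^{4,5}$. Its leading near term is $\epsilon^4p$, where

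$$
p=4|x|^{-1}*\Pi^{\mathrm{TF}}=2\ddot Q(t)|x|^{-1}+o(|x|^{-1}).
$$

By matching at the corner, the only term with exponent $-1$ in the order-$5$ wave coefficients is $2\ddot Q(t)/|X|$. It occurs in the coefficient of $\epsilon^5$ with no logarithm. Subtracting $w_Q$ and applying Lemma 2.3(b) proves the first assertion.

For the second assertion, take $n=3,4,5$ in turn. Subtract the trace-free free waves of order $n$ from $h$. The pair then has reduced order $(n,n+1)$, and $[\mathcal G]\in\langle x\rangle^{-1}\mathcal A^{2,n}$. Apply Proposition 4.1, and then run the induction in Proposition 4.3 from step $n$, using option (i) of Lemma 2.4. These operations do not change the wave coefficients of $h^{\mathrm{TF}}$ of order at most $n$. ∎

## 5. Uniform estimates

Fix a formal solution and substitute $\theta=c^2t$. An element of $\mathcal A^{3,3}$ is $O(\epsilon^{3-\nu}\langle X\rangle^{-\lambda})$ for every $\nu>0$, and $\langle X\rangle\ge\epsilon\langle x\rangle$. Since $\lambda<1$, it follows that for bounded $t$ and $i=0,1$,

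$$
|\nabla^\alpha\partial^ih^{\mathrm f}|\lesssim\epsilon^2\langle x\rangle^{-\lambda-i-|\alpha|},\qquad 
\phi^{\mathrm f}\text{ and }\epsilon\,\partial\phi^{\mathrm f}\text{ are bounded in }\mathcal S(\mathbb R^3). \tag{5.1}
$$

The errors of the formal solution satisfy

$$
|\nabla^\alpha\mathcal E^{\mathrm f}|+|\nabla^\alpha\mathcal K^{\mathrm f}|=O(\epsilon^\infty)\langle x\rangle^{-\lambda-2-|\alpha|},\qquad 
|\nabla^\alpha\partial^i\mathcal G^{\mathrm f}|=O(\epsilon^\infty)\langle x\rangle^{-\lambda-1-i-|\alpha|}. \tag{5.2}
$$

Implied constants in this section are independent of $c$.

### 5.1. The constraint equations

**Proposition 5.1.** *For large $c$, there are smooth data $(h,\partial_sh,\phi,\partial_s\phi)$ at $t=0$ that satisfy the constraints and $\mathcal G=0$. The matter data are those of $\phi^{\mathrm f}$, and*

$$
|\nabla^\alpha\partial^i(h-h^{\mathrm f})|=O(\epsilon^\infty)\langle x\rangle^{-\lambda-i-|\alpha|},\qquad i=0,1 .
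$$

*Proof.* Let $C^N_\sigma$ be the weighted Hölder space of exponent $1/2$ in which $\nabla^\alpha f=O(\langle x\rangle^{-\sigma-|\alpha|})$ for $|\alpha|\le N$. Since $0<\lambda<1$, the map $\Delta:C^{N+2}_\lambda\to C^N_{\lambda+2}$ is an isomorphism.

Let $\gamma^{\mathrm f}$ and $K^{\mathrm f}$ be the two fundamental forms of $\{t=0\}$ for the metric $\eta+h^{\mathrm f}$. By (3.2) and (5.2), the constraints hold up to $O(\epsilon^\infty)$ in every $C^N_{\lambda+2}$. Keep $\phi^{\mathrm f}$ and its normal derivative fixed. Using a variant of the ansatz of [CS06], seek

$$
\gamma_{ij}=\gamma^{\mathrm f}_{ij}+\mathsf a\,\delta_{ij},\qquad 
K_{ij}=K^{\mathrm f}_{ij}+\partial_i\mathsf b_j+\partial_j\mathsf b_i-\tfrac12(\operatorname{div}\mathsf b)\delta_{ij}.
$$

At flat data, the linearizations of $R_\gamma-|K|^2+(\operatorname{tr}K)^2$ and $\operatorname{div}K-d\operatorname{tr}K$ in these directions are $-2\Delta\mathsf a$ and $\Delta\mathsf b$. The constraints thus take the form

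$$
(-2\Delta\mathsf a,\Delta\mathsf b)=e+\mathcal N(\mathsf a,\mathsf b),\qquad e=O(\epsilon^\infty),\quad \mathcal N(0,0)=0 .
$$

By (5.1), $\mathcal N:C^{N+2}_\lambda\to C^N_{\lambda+2}$ has Lipschitz constant $O(\epsilon^2)$ on the ball of radius $\epsilon^2$. The contraction principle gives a solution of size $O(\epsilon^\infty)$. By uniqueness, the solutions for different $N$ agree when $c$ is large. For each fixed large $c$, scaled Schauder estimates give smoothness and weighted bounds of every order.

Keep the lapse and shift of $\eta+h^{\mathrm f}$, and determine $\partial_sg_{ij}$ from $K$. The equation $\mathcal G=0$ is an invertible linear algebraic system for $\partial_sg_{0\mu}$, and it determines these last four components. The stated bounds follow from those for $(\mathsf a,\mathsf b)$ and from (5.2). ∎

### 5.2. Nonlinear stability

We use the local energy estimate for the flat wave equation in three space dimensions [MS06, MT12]. If $\Box u=F_1+F_2$ on $[0,s_*]\times\mathbb R^3$ and $u(0)\in\dot H^1$, then

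$$
\|\langle x\rangle^{-1}\partial u\|_{L^2L^2}+\|\langle x\rangle^{-2}u\|_{L^2L^2}
\lesssim\|\partial u(0)\|_{L^2}+\|\langle x\rangle F_1\|_{L^2L^2}+\|F_2\|_{L^1L^2}. \tag{5.3}
$$

The constant does not depend on $s_*$. Here and below, time integrals are taken in the variable $s$.

For a solution of the reduced equations, put $v=h-h^{\mathrm f}$ and $\varphi=\phi-\phi^{\mathrm f}$. Define

$$
W=\|\partial v\|_{H^N},\qquad Y=\|\varphi\|_{H^N}+\epsilon\|\partial\varphi\|_{H^N}.
$$

**Proposition 5.2.** *Let $N\ge4$, $T>0$ and $k>1$. Suppose that smooth data satisfy $v(0)\in\dot H^1$ and*

$$
Y(0)+c^{3/2}W(0)\lesssim\epsilon^k .
$$

*Then, for large $c$, the reduced equations have a solution for $0\le t\le T$, and on this interval*

$$
Y+cW\lesssim\epsilon^k .
$$

*Proof.* By the local theory of quasilinear wave equations [CB09], it suffices to prove the bound under the bootstrap assumptions

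$$
Y\le\epsilon,\qquad W\le\epsilon^2 .
$$

The Hardy and Sobolev inequalities give

$$
\|\langle x\rangle^{-1}v\|_{L^2}+\|v\|_{W^{N-1,\infty}}\lesssim W,\qquad \|vf\|_{H^N}\lesssim W\|f\|_{H^N}.
$$

Together with (5.1), they show that $H=H(h)$ and $\Lambda(h)-1$ are multipliers on $H^N$ of norm $O(\epsilon^2)$. They also show that the first derivatives of these coefficients are $O(\epsilon^2)$ in $W^{N,\infty}+H^N$.

*The difference equations.* Subtracting the equations for the formal solution gives

$$
(\Box+H\partial\nabla)v=-\mathcal E^{\mathrm f}+f_1+f_2,\qquad 
(\Box+H\partial\nabla-c^2\Lambda)\varphi=-\mathcal K^{\mathrm f}+f_3 .
$$

Here $f_1$ is the part of $-16\pi\epsilon^4\Lambda\mathsf T$ that is bilinear in $\phi^{\mathrm f}$ and $\varphi$. Each of its terms has a Schwartz factor, so

$$
\|\langle x\rangle f_1\|_{H^N}\lesssim\epsilon^2Y. \tag{5.4}
$$

Up to smooth coefficients depending on $h$ and $h^{\mathrm f}$, the terms of $f_2$ have the forms

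$$
v\,\partial\nabla h^{\mathrm f},\quad v\,(\partial h^{\mathrm f})^2,\quad \partial h^{\mathrm f}\,\partial v,\quad (\partial v)^2,\quad 
\epsilon^2v\,(\phi^{\mathrm f},\epsilon\partial\phi^{\mathrm f})^2,\quad \epsilon^2(\varphi,\epsilon\partial\varphi)^2 .
$$

Consequently,

$$
\|f_2\|_{H^N}\lesssim\epsilon^2W+\epsilon^3Y. \tag{5.5}
$$

Finally,

$$
f_3=-\big(H(h)-H(h^{\mathrm f})\big)\partial\nabla\phi^{\mathrm f}+c^2\big(\Lambda(h)-\Lambda(h^{\mathrm f})\big)\phi^{\mathrm f}.
$$

After at most $N$ differentiations, each term of $f_3$ contains a Schwartz factor and at least one factor $\nabla^\alpha v$. Put the factor with the most derivatives in a weighted $L^2$ space, and the others in $L^\infty$. This gives

$$
\|f_3\|_{H^N}\lesssim c^2\ell,\qquad 
\ell=\|\langle x\rangle^{-2}v\|_{L^2}+\sum_{|\alpha|\le N-1}\|\langle x\rangle^{-1}\nabla^\alpha\partial v\|_{L^2}. \tag{5.6}
$$The quantity $\ell$ involves one derivative fewer than $W$. This allows us to estimate it by the flat inequality (5.3).

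*The metric.* Let $y(s)=\|Y\|_{L^2(0,s)}$. By the hypothesis and (5.2),

$$
W(0)+\|\mathcal E^{\mathrm f}\|_{L^1H^N}\lesssim\epsilon^{k+3/2}.
$$

Commute the equation for $v$ with $\nabla^\alpha$, $|\alpha|\le N$. The commutators are $O(\epsilon^2W)$ in $L^2$. The energy inequality for $\Box+H\partial\nabla$, with (5.4) and (5.5), gives

$$
W(s)\lesssim\epsilon^{k+3/2}+\epsilon^2\int_0^s(W+Y)\,ds' .
$$

Since $s\le cT$, we conclude that

$$
\sup_{[0,s]}W\lesssim\epsilon^{k+3/2}+\epsilon^{3/2}y(s). \tag{5.7}
$$

Now apply (5.3) to $\nabla^\alpha v$, $|\alpha|\le N-1$, with $F_1=\nabla^\alpha f_1$. Treat $H\partial\nabla v$ as part of the source; its $H^{N-1}$ norm is $O(\epsilon^2W)$. Using (5.4), (5.5) and (5.7), we get

$$
\|\ell\|_{L^2(0,s)}\lesssim\epsilon^{k+3/2}+\epsilon^2y+\int_0^s(\epsilon^2W+\epsilon^3Y)\,ds'
\lesssim\epsilon^{k+3/2}+\epsilon^2y. \tag{5.8}
$$

*The matter field.* Commute the equation for $\varphi$ with $\nabla^\alpha$, $|\alpha|\le N$, and use the multiplier $\epsilon^2\partial_s\overline{\nabla^\alpha\varphi}$. The resulting energy is comparable to $Y^2$. Derivatives of the coefficients contribute $O(\epsilon^2Y^2)$ to its rate of change. The commutators satisfy

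$$
\|[\nabla^\alpha,H]\partial\nabla\varphi\|_{L^2}\lesssim\epsilon Y,\qquad 
c^2\|[\nabla^\alpha,\Lambda]\varphi\|_{L^2}\lesssim Y .
$$

By (5.6), the Cauchy–Schwarz inequality and (5.8),

$$
Y(s)\lesssim\epsilon^k+\epsilon\int_0^s(Y+c^2\ell)\,ds'
\lesssim\epsilon^k+\epsilon^{1/2}y+c^{3/2}\|\ell\|_{L^2(0,s)}
\lesssim\epsilon^k+\epsilon^{1/2}y .
$$

Thus $Y(s)^2\lesssim\epsilon^{2k}+\epsilon\int_0^sY^2\,ds'$. Grönwall's inequality on $[0,cT]$ gives $Y\lesssim\epsilon^k$. Then $y\lesssim\epsilon^{k-1/2}$, and (5.7) gives $W\lesssim\epsilon^{k+1}$. Since $k>1$, both bootstrap assumptions are strictly improved for large $c$. ∎

### 5.3. Proofs of the main results

*Proof of Theorems 1.1 and 1.2.* For Theorem 1.1, start from $(h_0,\phi_0)$, which has order $3$ by Lemma 3.1. For Theorem 1.2, start from $(h',\phi')$. Proposition 4.3 gives a formal solution $(h^{\mathrm f},\phi^{\mathrm f})$. Proposition 5.1 gives exact data, which are asymptotically flat of order $\lambda$ by (5.1). Neither construction depends on $T$.

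Since $\lambda>1/2$, these data satisfy $v(0)\in\dot H^1$ and $W(0)=O(\epsilon^\infty)$ for every $N$. Also $Y(0)=0$. Proposition 5.2 with $N=4$ and $k=2$ gives a solution of the reduced equations on $[0,T]\times\mathbb R^3$ for $c\ge c_0(T)$. It is smooth by propagation of regularity.

At $t=0$ we have $\mathcal G=0$. By (3.2), the constraints then give $\partial_s\mathcal G=0$ there. Equation (3.3) is a homogeneous linear wave equation for $\mathcal G$, so $\mathcal G$ vanishes identically. Hence $(g,\phi)$ solves (1.1) in harmonic coordinates.

Apply Proposition 5.2 with arbitrary $N$ and $k$. By the Sobolev inequality, $v$, $\varphi$, $\partial v$, $\partial\varphi$ and all their spatial derivatives are $O(c^{-\infty})$ uniformly. The difference equations express higher time derivatives in terms of these, at the cost of finitely many powers of $c$. So all derivatives are $O(c^{-\infty})$.

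The expansions in Theorem 1.1 are now those of $(h^{\mathrm f},\phi^{\mathrm f})$, given by (P1). Their leading terms are those of $(h_0,\phi_0)$. If $\psi_-=\overline{\psi_+}$, the matter data are real, and $\phi$ is real by uniqueness. The bounds in Theorem 1.2 follow from the membership in Proposition 4.3. ∎

*Proof of Corollary 1.3.* Apply the same argument to the formal solution given by the second assertion of Proposition 4.4. In the wave zone, its trace-free part is $\epsilon^5w_Q+O(\epsilon^6|\log\epsilon|^J)$. ∎

## Appendix A. Index of notation

- $\epsilon=1/c$, $s=ct$, $X=x/c$ and $\theta=c^2t$; $[f]$ is the mean in $\theta$.
- $\mathcal D_R$ is the cone $\{t\ge0,\ t+|X|<R\}$.
- $\mathcal A^{a,b}$ is the polyhomogeneous class with near order $a$ and wave order $b$ (§2.1).
- $\mathcal S^a$, $\mathcal H^{a,b}$, $\mathcal F^{a,b}$ and $\mathcal M^a$ are the classes of localized terms, metrics, metric errors and matter fields (§2.2).
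- $\mathcal E$, $\mathcal K$ and $\mathcal G$ are the reduced Einstein, Klein–Gordon and gauge errors (§3.1).
- $(h_0,\phi_0)$ is the leading pair (§3.2), and $(h^{\mathrm f},\phi^{\mathrm f})$ is a formal solution.
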